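\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,text={140mm,221mm},centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{Montesinos links, Milnor invariants, and the slice-ribbon conjecture}
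\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 57K40}

\begin{abstract}
We show that a Montesinos link with at least two components is ribbon if and only if its Milnor invariants vanish, and we determine from its parameters when this happens. As a consequence, the slice-ribbon conjecture holds for all such links, including pretzel links with any number of strands, and it holds even for locally flat slice disks. The main step is to show that rational tangles generate a free subgroup of the concordance group of $2$-strand string links.
\end{abstract}

\maketitle

\section{Introduction}

Call a link in $S^3$ \emph{slice} if its components bound disjoint smooth disks in $D^4$, and \emph{topologically slice} if they bound disjoint locally flat disks. It is \emph{ribbon} if there are smooth disks on which the radius has no interior local maximum. Fox \cite{Fox} asked whether slice knots are ribbon. The \emph{slice-ribbon conjecture} predicts a positive answer, for links as well as for knots.

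The classical cases were settled using the double branched cover and Donaldson's theorem. They include $2$-bridge knots \cite{Lisca}, odd $3$-stranded pretzel knots \cite{GJ}, and a large family of Montesinos knots \cite{Lec12}; see \cite{Lec15,Saurabh} for further $3$-stranded pretzel knots. For links, Aceto \cite{Aceto} determined which Seifert fibered spaces over $S^2$ smoothly bound a rational homology $S^1\times D^3$, and announced the consequence that a slice $2$-component Montesinos link has a ribbon mutant. Aceto, Kim, Park and Ray \cite{AKPR} went on to prove the conjecture for $4$-stranded $2$-component pretzel links. They handled the mutant $P(p,q,-p,-q)$ by applying Donaldson's theorem to a filling of its $3$-fold branched cover, and they point out that their method is hard to carry out with more strands. Related results on pretzel links are in \cite{FHH,NST}.

We remove the restriction on the number of strands, allow arbitrary rational tangles, and drop the smoothness of the slice disks. For $r\in\Q$, let $T_r$ be the rational tangle of slope $r$. The \emph{Montesinos link} $M(r_1,\dots,r_n)$ is the closure of the horizontal product $T_{r_1}\cdots T_{r_n}$. The pretzel link $P(p_1,\dots,p_n)$ with all $p_i\neq0$ is $M(1/p_1,\dots,1/p_n)$.

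\begin{thmx}\label{thm:main}
The slice-ribbon conjecture holds for all Montesinos links and all pretzel links with at least two components. In fact, such a link is ribbon as soon as it is topologically slice.
\end{thmx}

This follows from a classification. We say that a list $(r_1,\dots,r_n)$ \emph{cancels} if $\sum r_i=0$ and the list can be emptied by repeatedly deleting either an integer entry or two adjacent entries whose sum is an integer. The second requirement says that a word is trivial in the group generated by the elements $[r]$ of $\Q/\Z$ subject to $[0]=[r][-r]=1$, so it is invariant under cyclic permutation.

\begin{theorem}\label{thm:classification}
Suppose that $L=M(r_1,\dots,r_n)$ has at least two components. The following are equivalent.
\begin{enumerate}
\item $L$ is ribbon.
\item $L$ is slice.
\item $L$ is topologically slice.
\item All Milnor invariants of $L$ vanish.
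\item $L$ has exactly two components and $(r_1,\dots,r_n)$ cancels.
\end{enumerate}
\end{theorem}

The substance is the implication from (4) to (5), which splits into two cases. If $L$ has two components, then either none or exactly two of the $r_i$ have even denominator. In the first case $L$ is the closure of a string link. Let $\cN$ be the set of non-zero $r\in\Q$ for which $T_r$ is a string link with linking number zero. It contains exactly one representative of each non-zero class in $\Q/\Z$ with odd denominator. The Milnor invariants of $T_r$ are encoded by its Artin automorphism $\Phi_r$ of the pronilpotent completion of a free group, and $\Phi_{-r}=\Phi_r^{-1}$.

\begin{theorem}\label{thm:free}
Let $n\geq1$ and $r_1,\dots,r_n\in\cN$, with $r_k+r_{k+1}\neq0$ for $1\leq k<n$. Then $\Phi_{r_1}\cdots\Phi_{r_n}\neq\Id$.
\end{theorem}

\begin{theorem}\label{thm:even}
Suppose that exactly two of the $r_i$ have even denominator and that all Milnor invariants of $M(r_1,\dots,r_n)$ vanish. Then $(r_1,\dots,r_n)$ cancels.
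\end{theorem}

Permuting the $r_i$ changes a Montesinos link by mutations, and these do not affect the double branched cover. This has been the obstacle in earlier work, also for knots \cite{Bryant,Miller}. Theorem~\ref{thm:classification} decides which orderings are slice. For example, let $p_1,\dots,p_k>1$ be distinct odd integers, and arrange the $2k$ numbers $\pm p_i$ around a circle. The resulting pretzel link is topologically slice exactly when the chords joining $p_i$ to $-p_i$ are disjoint. For $k=2$ this is the topological version of the key result of \cite{AKPR}.

Theorem~\ref{thm:free} has a further application. Di Prisa and Framba \cite{DF} proved that the concordance group $\mathcal C(2)$ of $2$-strand string links is not solvable, and deduced the same for the equivariant concordance group $\widetilde{\mathcal C}$ of strongly invertible knots. Alfieri and Boyle \cite{AB} conjectured that $\widetilde{\mathcal C}$ contains a non-abelian free group.

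\begin{corollary}\label{cor:free}
The string links $T_r$ with $r\in\cN$ and $r>0$ freely generate a subgroup of $\mathcal C(2)$, in both the smooth and the topological category. The group $\widetilde{\mathcal C}$ contains a free group of infinite rank.
\end{corollary}

Milnor invariants were used by Cha \cite{Cha} to separate mutant links in concordance. Our method avoids computing them. We twist by the tensor product of a dihedral representation and a representation by generic matrices. A relation among the $\Phi_r$ then gives an equality between two products of determinants (Proposition~\ref{prop:det}). This step follows the torsion formula for the Gassner determinant in \cite{KLW} and the use of $p$-group representations in \cite{Levine,CF}. The zeros of the two products must match. The dihedral factor forces the first letter of the relation to be matched with an inverse letter, and the generic factor forces the letters in between to form a shorter relation. This proves Theorem~\ref{thm:free} in Section~\ref{sec:free}. In Section~\ref{sec:even} we reduce Theorem~\ref{thm:even} to it, using actions of the link group on the Euclidean plane and a leading term argument. No gauge theory is needed.

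\begin{remark}
Knots have no Milnor invariants, and nothing here addresses the slice-ribbon conjecture for Montesinos or pretzel knots.
\end{remark}

\section{A link slicing obstruction and the construction of ribbon disks}\label{sec:prelim}

In this section we describe the group of a rational tangle, recall the obstruction, and deduce the remaining statements of the introduction from Theorems~\ref{thm:free} and~\ref{thm:even}.

\subsection{Rational tangles}
Our tangles lie in $D^2\times[0,1]$. They have two standard endpoints in the \emph{left disk} $D^2\times\{0\}$ and two in the \emph{right disk} $D^2\times\{1\}$. A \emph{string link} is a tangle consisting of two arcs, each joining a left endpoint to the corresponding right endpoint. Write $\pi(T)$ for the fundamental group of the complement of $T$, based on a line $\{*\}\times[0,1]$ with $*\in\partial D^2$. Write $F$ for the group of the twice punctured disk, and $i_0,i_1\colon F\to\pi(T)$ for the maps induced by the left and right disks.

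Identify the boundary sphere with the quotient of $\R^2$ by the group generated by the half-turns about the points of $\Z^2$. The endpoints are the images of $\Z^2$. The left and right disks are neighborhoods of the left and right edges of the unit square, and the base line lies inside this square. The group $F$ is free on $x$ and $y$, where in the left disk $x$ runs counterclockwise around $(0,0)$ and $y$ runs clockwise around $(0,1)$, both based through the square. The boundary of the disk is $h=x^{-1}y$, so $i_0(h)=i_1(h)$.

The lines of slope $r$ through lattice points project to two arcs on the sphere, and $T_r$ is obtained by pushing these into the ball. The tangle $\sigma=T_1$ is a single crossing, and
\begin{equation}\label{eq:flype}
\sigma T_r=T_r\sigma=T_{r+1}.
\end{equation}
Reflection in the middle disk takes $T_r$ to $T_{-r}$ and exchanges $i_0$ with $i_1$. Write $r=\beta/\alpha$ in lowest terms, with $\alpha\geq1$. If $\alpha$ is odd, both arcs run from left to right, and $T_r$ is a string link exactly when $\beta$ is even. If $\alpha$ is even, each arc has both ends on the same side. Hence a Montesinos link with $c\geq1$ even denominators has $c$ components. See \cite[Chapter~12]{BZ} for this background.

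Choose an odd integer $\gamma$ with $\beta\gamma\equiv1\pmod\alpha$, and set
\[
\eps_j=(-1)^{\lfloor j\gamma/\alpha\rfloor}\quad(0<j<\alpha),\qquad
w=b^{\eps_1}a^{\eps_2}b^{\eps_3}a^{\eps_4}\cdots\quad(\alpha-1\text{ letters}).
\]
Since $\gamma$ is odd, $\eps_{\alpha-j}=\eps_j$. If $\alpha$ is odd, then $j\mapsto k=j\gamma-\alpha\lfloor j\gamma/\alpha\rfloor$ permutes $\{1,\dots,\alpha-1\}$, and
\begin{equation}\label{eq:perm}
(-1)^j\eps_j=(-1)^k,\qquad j\equiv k\beta\pmod\alpha.
\end{equation}
The next lemma is the classical computation behind the presentation of $2$-bridge link groups; compare \cite{LS}. We include the proof to fix signs.

\begin{lemma}\label{lem:word}
The group $\pi(T_r)$ is free on meridians $a,b$ of the two arcs. We have $i_0(x)=a$. Moreover $i_0(y)=wbw^{-1}$ if $\alpha$ is odd, and $i_0(y)=waw^{-1}$ if $\alpha$ is even.
\end{lemma}

\begin{proof}
Pushing the two arcs into the ball sweeps out two disks, and cutting the tangle complement along them leaves a ball. So $\pi(T_r)$ is free on two meridians, and a loop on the sphere is the word that records its crossings with the two arcs.

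Choose $\gamma'$ with $\alpha\gamma'+\beta\gamma=1$, and let $e=(-\gamma,\gamma')$ and $f=(\alpha,\beta)$. These form a basis of $\Z^2$. The arcs lift to the lines $L_j=je+\R f$. The even lines correspond to $a$ and the odd lines to $b$. Give an upward crossing of the segment $je+[k,k+1]f$ the sign $(-1)^k$. This rule is invariant under the half-turns, so it coorients the two arcs. Put the base point between $L_0$ and $L_1$. For $0<j<\alpha$, the left edge crosses $L_j$ at $je+(j\gamma/\alpha)f$, so it reads $w$. The counterclockwise loops around $(0,0)$ and $(0,1)=\alpha e+\gamma f$ cross the arcs with signs $+1$ and $(-1)^\gamma=-1$, respectively.
\end{proof}

Translation by a lattice vector $v$ permutes the lines $L_j$. So the lemma applies equally to the edge from $v$ to $v+(0,1)$, with $a,b$ replaced by the meridians dual to the line through $v$ and to the next line.

A \emph{glide} of length $g\in\R$ along a directed line in the plane $\C$ is the reflection in that line followed by translation through $g$ along it. Conjugating by a glide whose axis has angle $\phi$ changes the angle of a directed axis from $\phi'$ to $2\phi-\phi'$. Suppose that $a$ and $b$ act as glides of lengths $g_a$ and $g_b$, along lines through $0$ with angles $0$ and $\theta$. The first $j-1$ letters of $w$ carry the direction of the axis of the $j$th letter to $e^{ij\theta}$. Therefore
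\begin{equation}\label{eq:glide}
w(0)=g_a\sum_{j\text{ even}}\eps_je^{ij\theta}+g_b\sum_{j\text{ odd}}\eps_je^{ij\theta}.
\end{equation}

\subsection{Milnor invariants}
For a group $G$, let $G_k$ be its lower central series and $\widehat G=\varprojlim G/G_k$. We use the following standard facts.

Let $L$ be a link with group $G$. All Milnor invariants of $L$ vanish if and only if the longitudes lie in $\bigcap G_k$. This is also equivalent to asking that the map from a free group to $G$, given by one meridian for each component, induce isomorphisms on all lower central quotients \cite{Milnor}. Topologically slice links have this property \cite{Stallings,Casson}.

For a string link $T$, both $i_0$ and $i_1$ induce isomorphisms on all lower central quotients \cite{Stallings}. The \emph{Artin automorphism} $\Phi_T=i_0^{-1}i_1$ of $\widehat F$ is a topological concordance invariant, and $\Phi_{TT'}=\Phi_T\Phi_{T'}$ \cite{HL}. It fixes $h$, and it conjugates $x$ and $y$ by the longitudes of the two strands. In particular, it is trivial on $F/F_3$ exactly when $T$ has linking number zero. The group of the closure of $T$ is obtained from $\pi(T)$ by setting $i_0=i_1$. So if the closure has vanishing Milnor invariants, then $\Phi_T=\Id$. We write $\Phi_r$ for $\Phi_{T_r}$.

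\begin{proposition}\label{prop:euler}
If $L=M(r_1,\dots,r_n)$ has $m\geq2$ components and vanishing Milnor invariants, then $m=2$ and $\sum r_i=0$.
\end{proposition}

\begin{proof}
The $2$-group $(\Z/2^j)^{m-1}\rtimes\Z/2$, with $\Z/2$ acting by $-1$, is generated by $m$ involutions outside $(\Z/2^j)^{m-1}$. It is nilpotent, so the group of $L$ maps onto it with meridians going to these involutions. Hence the first homology of the double branched cover surjects onto $(\Z/2^j)^{m-1}$ for all $j$, and has rank at least $m-1$. This cover is Seifert fibered over $S^2$ with Euler number $\pm\sum r_i$. Its first Betti number is $1$ if the sum is zero, and $0$ otherwise.
\end{proof}

We will use Theorem~\ref{thm:free} in the following form.

\begin{corollary}\label{cor:odd}
Suppose that $r_1,\dots,r_n$ have odd denominators and that $T=T_{r_1}\cdots T_{r_n}$ is a string link with $\Phi_T=\Id$. Then $(r_1,\dots,r_n)$ cancels.
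\end{corollary}

\begin{proof}
By \eqref{eq:flype}, $T=\sigma^mT_{r_1'}\cdots T_{r_n'}$, where $r_k'\in\cN\cup\{0\}$, $r_k'\equiv r_k\pmod1$, and $m=\sum(r_k-r_k')$. Since $T$ is a string link with linking number zero, $m=0$. By Theorem~\ref{thm:free}, the list $(r_k')$ can be emptied by deleting zeros and adjacent opposite entries.
\end{proof}

\subsection{Ribbon disks and the proof of Theorem~\ref{thm:main}}
The band move used below is well known; compare \cite{Lec12,AKPR}.

\begin{proposition}\label{prop:ribbon}
If $L=M(r_1,\dots,r_n)$ has two components and $(r_1,\dots,r_n)$ cancels, then $L$ is ribbon.
\end{proposition}

\begin{proof}
Read from left to right, a rational tangle $T_r$ can be drawn as a birth of two strands, then a braid on four strands, then a death of two strands. In the symmetric tangle $T_rT_{-r}$, one band move replaces the central death and birth by two parallel strands. The braid then cancels its inverse, leaving the trivial tangle and a split unknot. By \eqref{eq:flype}, a list that cancels with $k$ deleted pairs therefore gives $k$ band moves from $L$ to the unlink with $k+2$ components. So $L$ bounds a ribbon surface of Euler characteristic $2$ without closed components. As $L$ has two components, this surface consists of two disks.
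\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
We have seen that $(5)\Rightarrow(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$. Assume (4). By Proposition~\ref{prop:euler}, $L$ has two components. Apply Corollary~\ref{cor:odd} if all denominators are odd, and Theorem~\ref{thm:even} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:classification} leaves only pretzel links with a zero parameter. Such a link is a split union of connected sums of the torus links $T(2,p_i)$ with $p_i\neq0$. Suppose that it is topologically slice. Its linking numbers vanish, so all non-zero $p_i$ are odd, and each connected sum is a topologically slice knot. For odd $p\geq3$, the Levine--Tristram signature of $T(2,p)$ jumps at $e^{\pi i/p}$, and that of $T(2,p')$ does not when $|p'|<p$. By downward induction, $T(2,p)$ and $T(2,-p)$ occur equally often in each sum. So each sum is ribbon.
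\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
The tangle $T_{-r}$ is the concordance inverse of $T_r$, so the first statement follows from Theorem~\ref{thm:free}. By \cite[Section~4]{DF}, $\widetilde{\mathcal C}$ surjects onto the subgroup of $\mathcal C(2)$ given by string links with linking number zero and unknotted first strand. This subgroup contains the $T_r$ with $r\in\cN$. Lifts of free generators generate a free group.
\end{proof}

\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}

Fix $r_1,\dots,r_n\in\cN$ and a common multiple $N$ of their denominators. In Section~\ref{sub:poly} we attach a polynomial $\Delta_r$ to each of the letters $\pm r_k$ and study it near one point. In Section~\ref{sub:det} we turn a relation into an identity between matrix versions of these polynomials. In Section~\ref{sub:match} we compare the zeros of the two sides.

\subsection{The dihedral polynomial of a rational tangle}\label{sub:poly}
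Let $\Lambda=\Z[s^{\pm1},t^{\pm1},z^{\pm1}]$ and $R(\omega)=\left(\begin{smallmatrix}0&\omega\\ \omega^{-1}&0\end{smallmatrix}\right)$. Let $r=\beta/\alpha\in\cN$ with $\alpha\mid N$; note that $\alpha\geq3$ is odd. Define $U_r\colon\pi(T_r)\to GL_2(\Lambda)$ by
\[
U_r(a)=sR(1),\qquad U_r(b)=tR(z^{N/\alpha}).
\]
By Lemma~\ref{lem:word}, $U=U_ri_0$ sends $x$ to $sR(1)$ and $y$ to $tR(z^N)$, so it is independent of $r$. Using Fox derivatives, set
\[
\Delta_r(s,t,z)=\det U_r\bigl(\partial(wbw^{-1})/\partial b\bigr)\in\Lambda.
\]
Let $z_*=e^{4\pi i/N}$ and $p_*=(1,1,z_*)$. We write $\doteq$ for equality up to a unit.

\begin{lemma}\label{lem:gradient}
We have $\Delta_r(p_*)=0$, and $(s\partial_s\Delta_r,\,t\partial_t\Delta_r,\,z\partial_z\Delta_r)(p_*)$ is a non-zero multiple of $(i\tan\pi r,\,-i\tan\pi r,\,N)$.
\end{lemma}

\begin{proof}
Put $l=(\alpha-1)/2$, $\omega=z^{N/\alpha}$, $B=R(\omega)$ and $g=BR(1)=\diag(\omega,\omega^{-1})$. For $1\leq k\leq l$, the last $2k$ letters of $w$ are $b^{\eps_{2k}}a^{\eps_{2k-1}}\cdots b^{\eps_2}a^{\eps_1}$. The inverse of this word maps to $M_kg^{-k}$, where
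\[
M_k=s^{-(\eps_1+\eps_3+\dots+\eps_{2k-1})}\,t^{-(\eps_2+\eps_4+\dots+\eps_{2k})}.
\]
Let $f_\pm(\omega)=\sum_{\eps_{2k}=\pm1}M_k\omega^{-k}$, and let a bar denote the substitution $\omega\mapsto\omega^{-1}$. Then $U_r(w^{-1}\partial w/\partial b)=f_+(g)-t^{-1}f_-(g)B$. We have
\[
\partial(wbw^{-1})/\partial b=w\bigl(1+(1-b)w^{-1}\partial w/\partial b\bigr),
\]
and the second factor maps to $(1+f_++\bar f_-)(g)-(t\bar f_++t^{-1}f_-)(g)B$. Since $\det(u(g)-v(g)B)=u\bar u-v\bar v$, we obtain
\begin{equation}\label{eq:Delta}
\Delta_r\doteq1+\sum_{k=1}^lM_k(\omega^k+\omega^{-k})+(1-t^2)f_+\bar f_++(1-t^{-2})f_-\bar f_-.
\end{equation}
We may replace $\Delta_r$ by the right side.

At $p_*$ we have $\omega=\nu^2$, where $\nu=e^{2\pi i/\alpha}$. Put $\delta=\nu-\nu^{-1}$. For $s=t=1$, \eqref{eq:Delta} equals $\sum_{|j|\leq l}\omega^j$. Hence $\Delta_r=0$ and $z\partial_z\Delta_r=N/\delta$ at $p_*$. Also at $p_*$,
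\[
-\sum_{k\leq|j|\leq l}\omega^j=\frac{\nu^{2k-1}-\nu^{1-2k}}{\delta},\qquad
f_++f_-=\frac{\nu^{-1}-1}{\delta},\qquad \bar f_++\bar f_-=\frac{1-\nu}{\delta},
\]
and $f_+-f_-=\sum_k\eps_{2k}\nu^{-2k}$. It follows that
\[
2(f_+\bar f_+-f_-\bar f_-)=\frac1\delta\sum_k\eps_{2k}(\nu^{2k-1}-\nu^{2k}+\nu^{-2k}-\nu^{1-2k}).
\]
Differentiating \eqref{eq:Delta} now gives
\begin{align*}
\partial_s\Delta_r&=\frac1\delta\sum_k\eps_{2k-1}(\nu^{2k-1}-\nu^{1-2k}),\\
\partial_t\Delta_r&=\frac1\delta\sum_k\eps_{2k}(\nu^{2k-1}-\nu^{1-2k})-2(f_+\bar f_+-f_-\bar f_-)
=\frac1\delta\sum_k\eps_{2k}(\nu^{2k}-\nu^{-2k}).
\end{align*}
As $\eps_{\alpha-j}=\eps_j$, these equal $-\Sigma/\delta$ and $\Sigma/\delta$, where $\Sigma=\sum_{j=1}^{\alpha-1}(-1)^j\eps_j\nu^j$. Finally, by \eqref{eq:perm},
\[
\Sigma=\sum_{k=1}^{\alpha-1}(-\nu^\beta)^k=\frac{1-\nu^\beta}{1+\nu^\beta}=-i\tan\pi r.\qedhere
\]
\end{proof}

A \emph{cocycle} for a representation $\rho$ is a vector-valued function $u$ with $u(gg')=u(g)+\rho(g)u(g')$. Equivalently, it is an affine action with linear part $\rho$. The sum $c$ in the next proof is a combination of the covering linking numbers of a $2$-bridge knot, which go back to Burde \cite{Burde}.

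\begin{lemma}\label{lem:nonzero}
The Laurent polynomial $\Delta_r(s,s,z_*)$ is not zero.
\end{lemma}

\begin{proof}
For $t=s$ and $z=z_*$ we have $U(x)=U(y)$. So $U_r$ descends to a representation $\rho_s$ of the $2$-bridge knot group $K=\langle a,b\mid a=wbw^{-1}\rangle$. Let $\widetilde w$ be $w$ with $a$ and $b$ exchanged. Reading the relation along the right edge gives $b=\widetilde wa\widetilde w^{-1}$. Thus the longitude $\ell=w\widetilde wa^{-2H}$, where $H=\sum\eps_j$, commutes with $a$ in $K$. Moreover $\rho_s(\ell)=I$.

Let $\mathcal Z_s\subset\C^4$ be the space of pairs $(u(a),u(b))$ that define a cocycle of $K$ for $\rho_s$ with $u(\ell)=0$. Suppose that $\Delta_r(s,s,z_*)$ vanishes identically, and let $s\neq0,\pm1$. Then $\rho_s(a)-I$ is invertible. From $(\rho_s(a)-I)u(\ell)=(\rho_s(\ell)-I)u(a)=0$ we see that every cocycle vanishes on $\ell$. The coboundaries form a $2$-dimensional space. The vanishing of $\Delta_r$ gives a further cocycle, with $u(a)=0$ and $u(b)\neq0$. So $\dim\mathcal Z_s\geq3$. The equations defining $\mathcal Z_s$ depend continuously on $s$, and hence $\dim\mathcal Z_1\geq3$.

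On the other hand, $\rho_1(a)$ and $\rho_1(b)$ are the complexified reflections of the plane in the lines through $1$ and $\nu=e^{2\pi i/\alpha}$. Letting $a$ act as a glide of length $1$ and $b$ as a reflection does not define an action of $K$, because $a$ and $b$ are conjugate. So the cocycles form a proper subspace of $\C^4$.

Now let both act as glides of length $1$ along these lines. By \eqref{eq:glide}, $w(0)=c=\sum\eps_j\nu^j$, which is real. The linear part of $w$ is multiplication by $\nu^{-1}$. So $w$ carries the directed axis of $b$ to that of $a$, and we get an action of $K$. Symmetrically, $\widetilde w$ acts as $\zeta\mapsto\nu\zeta+c\nu$. Hence $\ell$ acts as translation by $2(c-H)$. Modulo $2\Z[\nu]$,
\[
c-H=\sum_{j=1}^{\alpha-1}\eps_j(\nu^j-1)\equiv\sum_{j=0}^{\alpha-1}(\nu^j-1)=-\alpha\equiv1,
\]
so this cocycle does not vanish on $\ell$. Therefore $\dim\mathcal Z_1\leq2$, a contradiction.
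\end{proof}

\begin{proposition}\label{prop:point}
Let $r=r_1$, and let $E\subset\C P^1$ be finite. There is a point $p\in(\C^*)^3$ such that:
\begin{enumerate}
\item $\Delta_r(p)=0$ and $\partial_z\Delta_r(p)\neq0$;
\item $\Delta_{r'}(p)\neq0$ for all $r'\in\{\pm r_1,\dots,\pm r_n\}$ other than $r$;
\item the values $\lambda=s\partial_s\Delta_r/\partial_z\Delta_r$ and $\kappa=t\partial_t\Delta_r/\partial_z\Delta_r$ at $p$ satisfy $\lambda+\kappa\neq0$ and $[\lambda:\kappa]\notin E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gradient}, the zero set of $\Delta_r$ near $p_*$ is the graph of a holomorphic function $z=\varphi(s,t)$. On this graph $\lambda=-s\partial_s\varphi$ and $\kappa=-t\partial_t\varphi$. At $p_*$ we have $\lambda=-\kappa\neq0$. If $\lambda/\kappa$ were constant, then $\varphi(s,s)$ would be constant, contrary to Lemma~\ref{lem:nonzero}. Distinct elements $r,r'$ of $\cN$ are distinct modulo $1$, so $\tan\pi r\neq\tan\pi r'$. By Lemma~\ref{lem:gradient} again, $\Delta_{r'}$ does not vanish identically on the graph. So a generic point of the graph has the stated properties.
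\end{proof}

\subsection{An identity between determinants}\label{sub:det}
Let $\mathbf X,\mathbf Y$ be $d\times d$ matrices of indeterminates, and let $\cR$ be the ring of formal power series over $\Lambda$ in their entries. Define $V\colon F\to GL_d(\cR)$ by $V(x)=I+\mathbf X$ and $V(y)=I+\mathbf Y$. It extends to $\widehat F$, by evaluating Magnus expansions. If $\Psi$ is the Artin automorphism of a string link, then $V\Psi i_0^{-1}$ is a representation of $\pi(T_r)$. Set
\[
\Delta_r[\Psi]=\det\bigl((V\Psi i_0^{-1})\otimes U_r\bigr)\bigl(\partial(wbw^{-1})/\partial b\bigr)\in\cR.
\]
Its constant term is $\Delta_r^d$. Write $\Psi_k=\Phi_{r_1}\cdots\Phi_{r_k}$ and $\Psi_0=\Id$.

\begin{proposition}\label{prop:det}
If $\Psi_n=\Id$, then
\[
\prod_{k=1}^n\Delta_{r_k}[\Psi_{k-1}]\doteq\prod_{k=1}^n\Delta_{-r_k}[\Psi_k]\quad\text{in }\cR.
\]
\end{proposition}

\begin{proof}
Let $\mathfrak m\subset\cR$ be the ideal generated by $2$, $s-1$, $t-1$, $z-1$ and the entries of $\mathbf X,\mathbf Y$. The rings $\cR_j=\cR/\mathfrak m^j$ are finite and local, with residue field $\Z/2$. Since $\cR$ is a Noetherian domain, $\bigcap\mathfrak m^j=0$. A matrix group over $\cR_j$ whose reduction modulo $\mathfrak m$ is a $2$-group is itself a $2$-group. In particular, the group $\Gamma$ generated by $sI$, $tI$ and the $R(z^m)$, $m\in\Z$, is residually nilpotent. So a homomorphism $\pi(T_r)\to\Gamma$ is determined by its composition with $i_0$, and also by its composition with $i_1$.

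The elements $i_1(x)$ and $i_1(y)$ are conjugate to $a$ and $b$. Hence $U_r$ sends them to $sR(z^m)$ and $tR(z^{m'})$ for some $m,m'$. Since $i_0(h)=i_1(h)$, we have $m'-m=N$. So $U_ri_1$ is the conjugate of $U$ by $\diag(z^m,1)$, a matrix that normalizes $\Gamma$. This has two consequences. First, conjugates of the $U_{r_k}$ fit together to give a representation $U_T$ of $\pi(T)$, where $T=T_{r_1}\cdots T_{r_n}$. Second, by the uniqueness above, the reflection that takes $T_r$ to $T_{-r}$ takes $U_r$ to a conjugate of $U_{-r}$.

Let $\rho=(Vi_0^{-1})\otimes U_T$, a representation of $\pi(T)$. On the disk after the $k$th tangle, its first factor is $V\Psi_k$. The cocycles of a free group of rank two form a copy of $\cR^{4d}$. Restricting cocycles from $\pi(T_{r_k})$ to the left and right disks is given by Fox Jacobians $J_k^0$ and $J_k^1$. By Lemma~\ref{lem:word}, $J_k^0$ is block triangular and $\det J_k^0=\Delta_{r_k}[\Psi_{k-1}]$. By reflection, $\det J_k^1\doteq\Delta_{-r_k}[\Psi_k]$, where the unit comes from the change of free basis.

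Now work over $\cR_j$. Cocycles are the lifts of $\rho$ to the group $\cR_j^{2d}\rtimes\rho(\pi(T))$. This is a finite $2$-group, so it is nilpotent. Since $i_0$ and $i_1$ induce isomorphisms on lower central quotients, lifts extend uniquely from either disk of $T_{r_k}$. So $J_k^0$ and $J_k^1$ are invertible over $\cR_j$, and every cocycle on the left disk of $T$ extends to $\pi(T)$. As $\Phi_T=\Id$, the extension takes the same values on the left and right disks of $T$. Thus
\[
J_n^1(J_n^0)^{-1}\cdots J_1^1(J_1^0)^{-1}=I\quad\text{over }\cR_j.
\]
Hence $\prod\det J_k^0\equiv\prod\det J_k^1$ modulo $\mathfrak m^j$ for every $j$, and the two products are equal.
\end{proof}

\subsection{Non-existence of a relation}\label{sub:match}
We need one fact about the free Lie algebra $\fL=\bigoplus\fL_m$ over $\C$ on two letters $X,Y$. We regard it as a subspace of the free associative algebra $\mathcal A$.

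\begin{lemma}\label{lem:lie}
Consider finitely many non-zero homogeneous elements $P\in\fL$, each of degree at least $3$. For all but finitely many $[\lambda:\kappa]\in\C P^1$, there are complex square matrices $X,Y$ such that $\lambda X+\kappa Y$ is diagonal with distinct diagonal entries, and the $(1,1)$ entry of every $P(X,Y)$ is non-zero.
\end{lemma}

\begin{proof}
Let $P$ have degree $m$, and write $Z=\lambda X+\kappa Y\neq0$. The centralizer of $Z$ in $\mathcal A$ is $\C[Z]$, so $\ad Z$ is injective on $\fL_{m-1}$. Hence the condition $P\in[Z,\fL_{m-1}]$ defines a Zariski closed subset of $\C P^1$. If this subset were everything, then $(\ad Z)^{-1}P$ would be a regular function of $(\lambda,\kappa)\in\C^2\setminus\{0\}$, homogeneous of degree $-1$. Such a function is zero, whereas $P\neq0$. So the subset is finite. Take $Z$ outside it, for every $P$.

By the Poincar\'e--Birkhoff--Witt theorem, $\fL$ is a direct summand of $\mathcal A$ under the adjoint action. So $P\notin[Z,\mathcal A]$. Complete $Z$ to a basis $Z,W$ of $\fL_1$. Encode the part of $P$ of degree $j$ in $W$ as a polynomial $f_j(z_0,\dots,z_j)$, by the rule
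\[
Z^{n_0}WZ^{n_1}\cdots WZ^{n_j}\longmapsto z_0^{n_0}\cdots z_j^{n_j}.
\]
Then $f_0=0$, and $\ad Z$ becomes multiplication by $z_0-z_j$. Therefore $f_j(z_0,\dots,z_{j-1},z_0)\neq0$ for some $j\geq1$. Substitute $Z=\diag(\zeta_1,\dots,\zeta_d)$ and $W=(W_{kl})$, with $d\geq m$. In the $(1,1)$ entry of $P$, the coefficient of $W_{12}W_{23}\cdots W_{j1}$ is $f_j(\zeta_1,\dots,\zeta_j,\zeta_1)$. So this entry is a non-zero polynomial. For large $d$, generic values of the $\zeta_k$ and $W_{kl}$ work for all the $P$ at once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Suppose that $r_1,\dots,r_n$ is a shortest counterexample, and put $r=r_1$. We claim that
\begin{equation}\label{eq:claim}
r_k=-r\quad\text{and}\quad\Psi_k=\Id\qquad\text{for some }k.
\end{equation}
Given this, $k\geq3$, because neither $r_1$ nor $r_2$ equals $-r$. Then $\Phi_{r_2}\cdots\Phi_{r_{k-1}}=\Id$ is a shorter counterexample. So it remains to prove \eqref{eq:claim}.

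\emph{Choices.} Whenever $\Psi_k\neq\Id$, let $m_k$ be the largest $m$ such that $\Psi_k$ is trivial on $F/F_m$. Linking numbers are zero, so $m_k\geq3$. In the Magnus expansion $x=1+X$, $y=1+Y$, the terms of degree $m_k$ in $\Psi_k(x)-x$ and $\Psi_k(y)-y$ are Lie polynomials, not both zero. They are equal, since $\Psi_k$ fixes $x^{-1}y$. Call their common value $P_k$. Let $E$ be the finite set excluded by Lemma~\ref{lem:lie} for the $P_k$. Choose $p=(s_0,t_0,z_0)$, with its numbers $\lambda,\kappa$, by Proposition~\ref{prop:point}. Then choose $d\times d$ matrices $X,Y$ by Lemma~\ref{lem:lie}, and write $Z=\lambda X+\kappa Y=\diag(\zeta_1,\dots,\zeta_d)$.

Map $\cR$ to $\C[[\xi,\tau]]$ by
\[
s=s_0,\quad t=t_0,\quad z=z_0+\xi,\quad \mathbf X=\tau X,\quad \mathbf Y=\tau Y.
\]
The factors in Proposition~\ref{prop:det} whose subscript is not $r$ become units, so
\begin{equation}\label{eq:local}
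\prod_{r_k=r}\Delta_r[\Psi_{k-1}]\doteq\prod_{r_k=-r}\Delta_r[\Psi_k]\quad\text{in }\C[[\xi,\tau]].
\end{equation}

\emph{The local form of $\Delta_r[\Psi]$.} The matrix defining $\Delta_r[\Psi]$ consists of four $d\times d$ blocks. Each block is a non-commutative power series over $\C[[\xi]]$, independent of $d$ and $\Psi$, evaluated at $X'=V\Psi(x)-I$ and $Y'=V\Psi(y)-I$. Since $\Delta_r$ has a simple zero at $p$, the $2\times2$ matrix of constant terms has rank one. So one block is invertible. Its Schur complement is a series $S$ without constant term, again independent of $d$ and $\Psi$, such that
\[
\Delta_r[\Psi]\doteq\det S(\xi,X',Y').
\]
When $d=1$, the left side is $\Delta_r(s_0(1+X'),t_0(1+Y'),z_0+\xi)$. This determines the linear terms of $S$. After multiplying $S$ by a non-zero constant, they are $\xi+\lambda X'+\kappa Y'$.

\emph{Comparing zeros.} We have $\tau^{-1}S(\tau\theta,\tau X,\tau Y)=\theta I+Z+O(\tau)$, and $\zeta_1$ is a simple eigenvalue of $Z$. By Hensel's lemma, there is $\theta=-\zeta_1+O(\tau)$ in $\C[[\tau]]$ for which the matrix
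\[
Q=\tau^{-1}S(\tau\theta,\tau X,\tau Y)=Z-\zeta_1I+O(\tau)
\]
has determinant zero. Substitute $\xi=\tau\theta$ in \eqref{eq:local}. The factor $\Delta_r[\Psi_0]$ on the left vanishes. Hence $\Delta_r[\Psi_k]$ vanishes for some $k$ with $r_k=-r$.

Suppose that $\Psi_k\neq\Id$, and write $m=m_k$ and $P=P_k(X,Y)$. For $\Psi=\Psi_k$ we have $X'=\tau X+\tau^mP+O(\tau^{m+1})$ and $Y'=\tau Y+\tau^mP+O(\tau^{m+1})$. Therefore
\[
\tau^{-1}S(\tau\theta,X',Y')=Q+\tau^{m-1}(\lambda+\kappa)P+O(\tau^m).
\]
Since $\det Q=0$, the determinant of this matrix is
\[
\tau^{m-1}(\lambda+\kappa)\,P_{11}\prod_{j>1}(\zeta_j-\zeta_1)+O(\tau^m).
\]
This is non-zero by our choices, a contradiction. So $\Psi_k=\Id$, which proves \eqref{eq:claim}.
\end{proof}

\section{Proof of Theorem~\ref{thm:even}}\label{sec:even}

After a cyclic permutation, $L=M(r_1,\dots,r_n)$ is the closure of
\[
T_q\,W_1\,T_{q'}\,W_2,
\]
where $q,q'$ have even denominators and $W_1,W_2$ are possibly empty products of rational tangles with odd denominators. Orient $L$, and let $K_j$ be the component that contains both strands of $W_j$. The group $G$ of $L$ is generated by the groups $\pi(T_{r_k})$, subject to identifying the groups of the disks that separate consecutive tangles. We assume that the Milnor invariants of $L$ vanish, so $\sum r_k=0$ by Proposition~\ref{prop:euler}. We first show that $q+q'$ is an integer, and then that $W_1$ and $W_2$ cancel separately.

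\subsection{The two even parameters}
For a fraction $r=\beta/\alpha$, with signs $\eps_j$ as in Lemma~\ref{lem:word}, set
\[
C_r^{\mathrm{ev}}(\psi)=\sum_{j\text{ even}}\eps_j\cos\Bigl(\frac{2j-\alpha}{\alpha}\,\psi\Bigr),\qquad
C_r^{\mathrm{od}}(\psi)=\sum_{j\text{ odd}}\eps_j\cos\Bigl(\frac{2j-\alpha}{\alpha}\,\psi\Bigr),
\]
where $0<j<\alpha$, and let $C_r=C_r^{\mathrm{ev}}+C_r^{\mathrm{od}}$. For even $\alpha$, changing the choice of $\gamma$ can only change the sign of $C_r^{\mathrm{od}}$. For odd $\alpha$ it has no effect.

\begin{lemma}\label{lem:longitude}
For all $\psi\in\R$ we have $|C_q^{\mathrm{od}}(\psi)|=|C_{q'}^{\mathrm{od}}(\psi)|$. For $j=1,2$, the function
\[
C_q^{\mathrm{ev}}+C_{q'}^{\mathrm{ev}}+2\sum_{r\text{ in }W_j}C_r
\]
is a constant multiple of $\cos\psi$.
\end{lemma}

\begin{proof}
Fix $g_1,g_2\in\R$. Let $N$ be a common multiple of the denominators $\alpha_k$ of the $r_k$, and take $\psi\in N\pi\Z[\frac12]$ with $\sin2\psi\neq0$. Such $\psi$ are dense in $\R$. Call a meridian \emph{positive} if it agrees with the orientation of $L$. Our convention is that a counterclockwise loop on the boundary of a tangle is positive at an endpoint where $L$ enters the tangle.

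\emph{An action of $G$ on the plane.} Put $\theta_k=2\psi/\alpha_k$ and $\phi_k=-2\psi(r_1+\dots+r_{k-1})$. In $\pi(T_{r_k})$, let the positive meridians among $a^{\pm1}$ and $b^{\pm1}$ act as glides whose axes have angles $\phi_k$ and $\phi_k+\theta_k$. The length is $g_j$ for a meridian of $K_j$. A positive meridian at a lattice point of the line $L_j$, based along a path in $\R^2$, then has an axis of angle $\phi_k+j\theta_k$. At the point $(v_1,v_2)$ this angle is $\phi_k+2\psi(v_2-r_kv_1)$. So the two angles are $\phi_k$ and $\phi_k+2\psi$ on the left disk, and $\phi_{k+1}$ and $\phi_{k+1}+2\psi$ on the right disk. Also $\phi_{n+1}=\phi_1$, because $\sum r_k=0$.

The element $h$ acts as a non-trivial rotation. Conjugate each of these actions by a translation so that the center of this rotation is $0$. A pair of glides with given lengths and given non-parallel directions is unique up to translation. So the actions agree on the separating disks, and they define an action $\rho$ of $G$.

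The linear parts of $\rho(G)$ form a finite $2$-group. Hence the translations in $\rho(G)$ form a finitely generated free abelian group $A$, and the quotients $\rho(G)/2^jA$ are finite $2$-groups. So $\rho(G)$ is residually nilpotent, and the longitudes of $L$ act trivially.

\emph{The longitude of $K_1$.} Consider a separating disk that meets $K_1$. Let $m$ be one of its two positive meridians among $x^{\pm1},y^{\pm1}$. We give the axis of $m$ a coordinate, whose origin is the point where it crosses the axis of the other meridian. Let $T$ be one of the two adjacent tangles, and let $O$ be the point where the axes of its generators $a$ and $b$ cross. In $\pi(T)$ we have $m=ucu^{-1}$ with $c\in\{a^{\pm1},b^{\pm1}\}$, and $u$ is unique up to right multiplication by a power of $c$. So $\rho(u)O$ is a point on the axis of $m$, well defined modulo $g_1\Z$. Call its coordinate the \emph{offset} of this endpoint of $T$.

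Suppose that an arc of $K_1$ in $T$ has meridians $m=ucu^{-1}$ and $m'=u'cu'^{-1}$ at its two ends. A parallel of the arc gives an element that conjugates $m'$ to $m$, and so lies in $u\langle c\rangle u'^{-1}$. This element carries the axis of $m'$ to the axis of $m$. Modulo $g_1\Z$, it shifts coordinates by the difference of the two offsets. The longitude is the product of these elements and a power of a meridian. It acts trivially, so
\begin{equation}\label{eq:offsets}
\sum(\text{offsets at exits})-\sum(\text{offsets at entries})\in g_1\Z.
\end{equation}

We group these terms by the sides of the tangles. The sides that meet $K_1$ are one side of $T_q$, one side of $T_{q'}$, and both sides of each tangle in $W_1$. Each has one entry and one exit. Fix such a side of $T_r$. By the remark after Lemma~\ref{lem:word}, we may assume that it is the left side and that the entry is $(0,0)$. Then $a=i_0(x)$ and $i_0(y)$ are positive. After an isometry of the plane, $O=0$ and the axes of $a$ and $b$ have angles $0$ and $\theta=2\psi/\alpha$. The length of $a$ is $g_1$. The length of $b$ is $g_1$ if $\alpha$ is odd, and $\pm g_2$ if $\alpha$ is even. By \eqref{eq:glide} and the symmetry $\eps_{\alpha-j}=\eps_j$,
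\[
w(0)=Ce^{i\psi},\qquad
C=\begin{cases}g_1C_r(\psi)&\text{if $\alpha$ is odd,}\\ g_1C_r^{\mathrm{ev}}(\psi)\pm g_2C_r^{\mathrm{od}}(\psi)&\text{if $\alpha$ is even.}\end{cases}
\]
The axis of $i_0(x)$ is the real line. The axis of $i_0(y)$ passes through $Ce^{i\psi}$ with angle $2\psi$. They cross at
\[
\frac{C}{2\cos\psi}=Ce^{i\psi}-\frac{C}{2\cos\psi}\,e^{2i\psi}.
\]
So the entry has offset $-C/(2\cos\psi)$ and the exit has offset $C/(2\cos\psi)$. The side contributes $C/\cos\psi$ to \eqref{eq:offsets}.

Taking $(g_1,g_2)=(0,1)$ gives the first statement on a dense set of $\psi$, and so for all $\psi$. Taking $(g_1,g_2)=(1,0)$ shows that the function in the second statement, for $j=1$, is an integer times $\cos\psi$ on a dense set. This integer is constant on a small interval by continuity, and the identity extends to all $\psi$ by analyticity. The case $j=2$ is symmetric.
\end{proof}

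\begin{proposition}\label{prop:opposite}
The sum $q+q'$ is an integer.
\end{proposition}

\begin{proof}
Write $q=\beta/\alpha$, and let $\beta'$ be an inverse of $\gamma$ modulo $2\alpha$. Then $\beta'$ is odd and $\beta'\equiv\beta\pmod\alpha$. For each odd $j\in(0,\alpha)$ there is a unique odd $k\in(0,\alpha)$ with $j\gamma\equiv\eps_jk\pmod{2\alpha}$, and $j\mapsto k$ is a bijection. Hence
\[
C_q^{\mathrm{od}}(\pi/2)=\sum_{j\text{ odd}}\eps_j\sin\frac{\pi j}{\alpha}=\sum_{k\text{ odd}}\sin\frac{\pi k\beta'}{\alpha}=\frac1{\sin(\pi\beta'/\alpha)}.
\]
The same holds for $q'$. By Lemma~\ref{lem:longitude}, $|\sin\pi q|=|\sin\pi q'|$, so $q'\equiv\pm q\pmod1$.

Suppose that $q'\equiv q\pmod 1$. Let $e_j$ be the sum of the parameters of $W_j$. Then $2q+e_1+e_2\equiv0\pmod1$, so $2q$ has odd denominator. The definitions give $C_q^{\mathrm{ev}}=C_{q'}^{\mathrm{ev}}=C_{2q}$.

For a fraction $r$ with odd denominator $\alpha$, consider the formal sum $\mu_r=\sum_{k=1}^{\alpha-1}\eps_k[k/\alpha]$. It lies in the free abelian group on the rationals in $(0,1)$ with odd denominator. By the symmetry of the signs, $C_r(\psi)=\sum_k\eps_ke^{i(2k/\alpha-1)\psi}$. The frequencies lie in $(-1,1)$, and distinct exponentials are linearly independent. So Lemma~\ref{lem:longitude} gives
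\[
\mu_{2q}+\sum_{r\text{ in }W_j}\mu_r=0\qquad(j=1,2).
\]
Define a homomorphism to $\Q/\Z$ by $[k/\alpha]\mapsto-2(-1)^kk/\alpha$. It is well defined, since the denominators are odd. By \eqref{eq:perm}, it sends $\mu_r$, for $r=\beta/\alpha$, to
\[
-2\sum_{k=1}^{\alpha-1}(-1)^kk\,\frac\beta\alpha=-(\alpha-1)\frac\beta\alpha\equiv r\pmod1.
\]
Hence $2q+e_1\equiv2q+e_2\equiv0\pmod1$. Together with $2q+e_1+e_2\equiv0$, this gives $2q\equiv0$. So $q+q'$ is an integer in this case too.
\end{proof}

\subsection{Triviality of the two string links}
By Proposition~\ref{prop:opposite} and \eqref{eq:flype}, we can move crossings around so that $q'=-q$ and $W_1$ is a string link with linking number zero. This does not affect whether the list of parameters cancels. Since $\sum r_k=0$, the tangle $W_2$ is also a string link. By Corollary~\ref{cor:odd}, Theorem~\ref{thm:even} follows once we show that $\Phi_{W_1}=\Phi_{W_2}=\Id$.

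\begin{lemma}\label{lem:derivation}
Let $H$ and $Z$ be non-zero homogeneous Lie polynomials over $\Q$ in $X,Y$, of degree at least $2$. The derivation $D$ with $D(X)=Z$ and $D(Y)=0$ satisfies $D(H)\neq0$.
\end{lemma}

\begin{proof}
Order words of equal length lexicographically, with $X>Y$. Let $\bar H$ and $\bar Z$ be the greatest words occurring in $H$ and $Z$. Both begin with $X$, by the triangularity of the Lyndon basis \cite[Theorem~5.1]{Reutenauer}. For a word $u$ containing $X$, let $u^+$ be the greatest word obtained by replacing one $X$ by $\bar Z$.

We claim that $u>v$ implies $u^+>v^+$. At the first position where they differ, $u$ has $X$ and $v$ has $Y$. If the replacement giving $v^+$ is made before this position, make the same replacement in $u$. If it is made after this position, replace that $X$ in $u$. In both cases the result exceeds $v^+$. So the coefficient of $\bar H^+$ in $D(H)$ is a positive integer times the product of the coefficients of $\bar H$ and $\bar Z$.
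\end{proof}

\begin{proposition}\label{prop:trivial}
We have $\Phi_{W_1}=\Phi_{W_2}=\Id$.
\end{proposition}

\begin{proof}
Let $\pi=\pi(T_q)$, and identify it with $\pi(T_{-q})$ by reflection. The two tangles give homomorphisms $\iota,\iota'\colon\pi\to G$. Both are onto on abelianizations, since each tangle meets both components. So they induce surjections $\pi/\pi_k\to G/G_k$. These finitely generated nilpotent groups are isomorphic, because the Milnor invariants vanish, so the surjections are isomorphisms. Let $\Theta=\iota^{-1}\iota'$, an automorphism of $\widehat\pi$. The string link $W_1$ joins the right disk of $T_q$ to its mirror image, and $W_2$ does the same for the left disk, in the opposite direction. Therefore
\begin{equation}\label{eq:Theta}
\Theta\, i_1=i_1\Phi_{W_1},\qquad\Theta\, i_0=i_0\Phi_{W_2}^{-1}.
\end{equation}
Put $\Upsilon_1=\Phi_{W_1}$ and $\Upsilon_0=\Phi_{W_2}^{-1}$, and suppose that they are not both trivial.

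The elements $x_0=i_0(x)$ and $x_1=i_1(x)$ are meridians of the two arcs of $T_q$, so they form a basis of $\widehat\pi$. Embed $\widehat\pi$ in $\Q\langle\langle X_0,X_1\rangle\rangle$ by $x_j\mapsto\exp X_j$. Logarithms of group elements are Lie series, and $\Theta$ extends to a continuous automorphism of this algebra. Give $X_0$ weight $1$ and $X_1$ weight $\sqrt2$. By Lemma~\ref{lem:word}, $h$ maps to $a^{-1}waw^{-1}$, which is a non-trivial commutator in $\pi$. So the lowest weight part $H$ of its logarithm is a Lie polynomial of some bidegree $(m_0,m_1)$, with $m_0,m_1\geq1$. By \eqref{eq:Theta}, $\Theta$ fixes this logarithm.

Use $x,h$ as a basis of $F$, and write $X=\log x$ and $\eta=\log h$. If $\Upsilon_j\neq\Id$, then $\log\Upsilon_j(x)-X$ is a non-zero Lie series in $X,\eta$, since $\Upsilon_j$ fixes $h$. All its terms involve $X$, since $\Upsilon_j(x)$ is conjugate to $x$. Give $X$ the weight of $X_j$, and $\eta$ the weight of $H$. These two weights are rationally independent. So the lowest weight part $Z_j(X,\eta)$ of the series has a single bidegree $(1+k_j,l_j)$, with $k_j\geq0$.

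We have $k_1\geq1$. Indeed, $\Upsilon_1(x)$ is the conjugate of $x$ by a longitude of $W_1$. This longitude dies when $x$ is set to $1$, because the linking number is zero. So $X$ is the only term of $\log\Upsilon_1(x)$ that is linear in $X$.

By the Shirshov--Witt theorem \cite[Theorem~2.5]{Reutenauer}, the linearly independent elements $X_j$ and $H$ freely generate a Lie subalgebra. So $Z_j(X_j,H)\neq0$, and \eqref{eq:Theta} gives
\[
\Theta(X_j)=X_j+Z_j(X_j,H)+(\text{terms of higher weight}).
\]
The term $Z_j(X_j,H)$ has weight $\wt X_j+\delta_j$, where $\delta_j=k_j\wt X_j+l_j\wt H>0$. If $\Upsilon_j=\Id$, then $\Theta(X_j)=X_j$, and we put $\delta_j=\infty$.

If $\delta_0=\delta_1<\infty$, then comparing the coefficients of $1$ and $\sqrt2$ gives
\[
k_0=(l_1-l_0)m_0,\qquad k_1=(l_0-l_1)m_1.
\]
This is impossible, since $k_0\geq0$ and $k_1\geq1$. So $\delta_j<\delta_{1-j}$ for some $j$. Let $D$ be the derivation with $D(X_j)=Z_j(X_j,H)$ and $D(X_{1-j})=0$. The part of $\Theta(\log h)-\log h$ of weight $\wt H+\delta_j$ is $D(H)$. Hence $D(H)=0$, contrary to Lemma~\ref{lem:derivation}.
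\end{proof}

This completes the proof of Theorem~\ref{thm:even}, and with it the proofs of Theorem~\ref{thm:classification} and Theorem~\ref{thm:main}.

\end{document}
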